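# Weil bounds for operator norms and the sharp algebraic regularity lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the operator norm of any matrix of point counts or exponential sums over $\mathbb F_q$ is governed by an integer power of $\sqrt q$, with a constant depending only on the complexity. Hence any saving over such a power improves itself to a saving of $\sqrt q$. We deduce a sparse algebraic regularity lemma. It contains Tao's algebraic regularity lemma with the optimal exponent $1/2$ that he suggested, and it extends Vinh's point–line theorem to every nondegenerate two-parameter family of plane curves. Further consequences are a Weil bound for representations of algebraic groups, the bound $O_k(\sqrt q)$ for the nontrivial eigenvalues of the graphs $D(k,q)$, and an Elekes–Szabó theorem over all finite fields with an optimal error term.

## 1. Introduction

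### 1.1. Previous results

Vinh [Vi] proved that a set $A$ of points and a set $B$ of lines in $\mathbb F_q^2$ have $|A||B|/q+O(\sqrt{q|A||B|})$ incidences. Sharp bounds of this kind have been found one family at a time, usually by diagonalizing a matrix. Without symmetry one estimates a fixed moment of the matrix and loses a power of $q$. To our knowledge the best results are the following.

* **Incidences.** For the curves $t=J(x)+aF(x)+bG(x)+\lambda ab$, Zhi [Zh] obtained $q^{5/8}$ in place of $q^{1/2}$. He reached $q^{1/2}$ when $(F,G)$ parametrizes a line or conic. Arala and Chow [AC] obtained $q^{5/6}$ for another family. The Szemerédi–Trotter theorems of Lewko [L1] and Le Quang-Ham [LQ] are very strong over prime fields. However, they are only upper bounds, and they contain the term $|A||B|/p$, where $p$ is the characteristic.
* **Regularity.** Tao's algebraic regularity lemma [T1] has error $q^{-1/4}$; see [PS, T2] for all characteristics. Tao suggested that $q^{-1/2}$ might always hold [T1, §1.2].
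* **Expansion.** Following Bukh and Tsimerman [BT], Tao showed in large characteristic that a polynomial without additive or multiplicative structure has $|P(A,B)|\gg q$ once $|A||B|\ge Cq^{15/8}$.
* **Polynomial progressions.** After [BC, Pe], Dong, Li and Sawin [DLS] found progressions $x,x+P_1(y),x+P_2(y)$ in all sets of size $Cq^{11/12}$. Lewko [L2] reached $q^{5/6}$ for $x,x+y,x+y^2$.

### 1.2. The main theorems

A *trace function* is a sequence of functions $f_m:\mathbb F_{q^m}^N\to\mathbb C$, $m\ge1$, coming from a mixed $\ell$-adic complex. It has a complexity $\operatorname{cx}(f)$, defined in §2. Point counts and character sums in algebraic families are examples, with complexity bounded in terms of the numbers of variables and equations and their degrees. We write $\|\cdot\|$ for the $\ell^2$ operator norm of a matrix. We write $\|\cdot\|_2$ for the $\ell^2$ norm of a function, which for a matrix is the Hilbert–Schmidt norm.

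**Theorem 1.** *Let $K$ be a nonzero trace function on $\mathbb A^N\times\mathbb A^{N'}$ over $\mathbb F_q$, and view each $K_m$ as a matrix. There is an integer $w$ such that*
$$\|K_m\|\le C_{N,N'}\operatorname{cx}(K)\,q^{mw/2}\quad\text{for all }m\ge1,\qquad \limsup_{m\to\infty}q^{-mw/2}\|K_m\|\ge1 .$$
*In particular, if $a\in\mathbb Z$ and $\|K_m\|=o(q^{m(a+1)/2})$ as $m\to\infty$, then $\|K_1\|\le C_{N,N'}\operatorname{cx}(K)q^{a/2}$.*

For a single exponential sum, using integrality of weights to improve a weak estimate is a classical idea; see Hooley [Ho]. The singular values of $K_m$ are not Frobenius eigenvalues, and their number grows with $q^m$. Theorem 1 says that the same principle nevertheless holds for the largest of them.

A constructible set has *complexity at most $M$* if it is a Boolean combination of at most $M$ equations of degree at most $M$ in at most $M$ variables. A *definable set* of complexity at most $M$ is a subset of $\mathbb F_q^N$, $N\le M$, given by a first-order ring formula with parameters, of length at most $M$. A *definable weight* of complexity at most $M$ is an integer-valued function, bounded by $M$, whose level sets are such sets. Below, "bounded", $C$ and implied constants depend only on $M$, unless we say otherwise. There is no restriction on the characteristic unless one is stated.

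Let $X$, $Y$ and $\emptyset\ne Z\subset X\times Y$ be constructible over $\mathbb F_q$. Put
$$n=\dim X,\qquad n'=\dim Y,\qquad c=n+n'-\dim Z,\qquad w=2\dim Z-n-n'.$$
Call $Z$ **strictly balanced** if
$$2\dim\bigl(Z\cap(X'\times Y')\bigr)-\dim X'-\dim Y'<w$$
for all irreducible locally closed $X'\subset X$ and $Y'\subset Y$ over $\overline{\mathbb F}_q$ with $\dim X'+\dim Y'<n+n'$. Here $\dim\emptyset=-\infty$.

**Theorem 2 (sparse algebraic regularity).** *Let $Z\subset X\times Y$ be strictly balanced, and let $K$ be a definable weight on $X(\mathbb F_q)\times Y(\mathbb F_q)$ supported on $Z$, all of complexity at most $M$. Then $X(\mathbb F_q)$ and $Y(\mathbb F_q)$ have partitions into boundedly many definable cells of bounded complexity such that*
$$\|K-q^{-c}D\|\le Cq^{(w-1)/2}.$$
*Here $D$ is constant on each product of cells, and its values lie in a finite subset of $\mathbb Q$ depending only on $M$.*

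The hypothesis is necessary for the conclusion to hold for $K=1_Z$ over all extensions $\mathbb F_Q$. Indeed, for suitable large $Q$, the point sets $A,B$ of a violating pair $X',Y'$ span $\gg Q^{w/2}\sqrt{|A||B|}$ edges, whereas $Q^{-c}|A||B|\ll Q^{(w-1)/2}\sqrt{|A||B|}$.

### 1.3. Consequences

**Corollary 3 (sharp algebraic regularity).** *Let $V,W\neq\emptyset$ and $E\subset V\times W$ be definable of complexity at most $M$. There are partitions into definable sets $V_i$, $W_j$ of bounded complexity, with $|V_i|\gg|V|$ and $|W_j|\gg|W|$, such that for all $A\subset V_i$ and $B\subset W_j$,*
$$\bigl||E\cap(A\times B)|-d_{ij}|A||B|\bigr|\le Cq^{-1/2}\sqrt{|V_i||W_j||A||B|}.$$
*Here $d_{ij}$ is the density of $E$ in $V_i\times W_j$.*

The Paley graph shows that the exponent $1/2$ is optimal.

**Corollary 4 (Vinh's bound for all families of curves).** *Let $f\in\mathbb F_q[x_1,x_2,y_1,y_2]$ be nonconstant of degree at most $M$. Suppose that $f$ vanishes on no product $X'\times Y'$ of subvarieties of $\mathbb A^2$ over $\overline{\mathbb F}_q$ with $\dim X'+\dim Y'=2$. Then, with $D$ as in Theorem 2, all $A,B\subset\mathbb F_q^2$ satisfy*
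$$I(A,B):=\#\{(x,y)\in A\times B:f(x,y)=0\}=\frac1q\sum_{A\times B}D+O\bigl(\sqrt{q|A||B|}\bigr).$$
*There is $\varepsilon_M>0$ such that one may take $D=1$ whenever $|I(A,B)-|A||B|/q|\le\varepsilon_Mq^3$ for all $A,B$.*

The density $D$ is needed in general. For example, $x_1y_1=(x_2-y_2)^2$ forces $x_1y_1$ to be a square.

**Theorem 5 (non-abelian Weil bound).** *Let $G\subset GL_N$ be a connected algebraic group and $V\subset G$ a geometrically irreducible subvariety of dimension $d$, both defined over $\mathbb F_q$ and of complexity at most $M$. Suppose that, over $\overline{\mathbb F}_q$, $V$ lies in no coset of a proper closed subgroup. Then*
$$\Bigl\|\sum_{v\in V(\mathbb F_q)}\rho(v)\Bigr\|\le Cq^{d-1/2}$$
*for every irreducible unitary representation $\rho$ of $G(\mathbb F_q)$, apart from exceptions whose dimensions sum to at most $C$. If $G$ is semisimple and simply connected, the bound holds for every nontrivial $\rho$.*

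Thus every such curve in $SL_N$ gives a Cayley graph that is Ramanujan up to a constant factor. The commutative case is classical. For dense definable subsets of general groups, Pillay and Stonestrom [PSt] obtained a saving of $q^{-1/8}$.

Ustimenko conjectured that the eigenvalues other than $\pm q$ of the high-girth graphs $D(k,q)$ of [LU] are at most $2\sqrt q$ in absolute value. This is known for small $k$ [CLS, GT]. We obtain the conjectured exponent for every $k$, though not the constant.

**Theorem 6.** *Every eigenvalue of $D(k,q)$ other than $\pm q$ is $O_k(\sqrt q)$.*

Call a constructible set $S\subset\mathbb A^3$ an *admissible surface* if its closure is a geometrically irreducible surface and it meets each axis-parallel line in a finite set. A geometrically irreducible surface whose equation involves all three variables becomes admissible after deleting boundedly many lines.

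Call $S$ *group-like* if the following holds over some algebraically closed extension $k$ of the base field. There are a generic point $(x_1,x_2,x_3)$ of $S$, a connected one-dimensional algebraic group, and points $g_1,g_2,g_3$ of that group, such that $g_1+g_2+g_3=0$ and $\overline{k(x_i)}=\overline{k(g_i)}$ for each $i$. This is the exceptional case of Elekes and Szabó [ES].

**Theorem 7 (Elekes–Szabó over finite fields).** *Let $S$ be an admissible surface over $\mathbb F_q$ that is not group-like, and let $\mu$ be a definable weight supported on $S$, both of complexity at most $M$. There is a partition of $\mathbb F_q$ into definable cells of bounded complexity and size $\gg q$ such that, for all cells $V_1,V_2,V_3$ and all $A_i\subset V_i$,*
$$\sum_{A_1\times A_2\times A_3}\mu=\theta\,\frac{|A_1||A_2||A_3|}{q}+O\Bigl(q^{1/4}\sqrt{|A_1||A_2||A_3|}\Bigr).$$
*Here $\theta=\theta(V_1,V_2,V_3)$ lies in a finite set depending only on $M$.*

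The exponent $1/4$ is optimal: take $q=r^2$, any such $S$ defined over $\mathbb F_r$, and count the points of $S$ in $\mathbb F_r^3$.

**Corollary 8.** *Let $P\in\mathbb F_q[x,y]$ have degree $d$, and let the characteristic be large in terms of $d$. Suppose that $P$ is not of the form $H(F(x)+G(y))$ or $H(F(x)G(y))$ with polynomials $F,G,H$ over $\overline{\mathbb F}_q$. Then for $|A|,|B|\ge2d$,*
$$|P(A,B)|\gg_d\min\bigl(q,\ |A||B|/\sqrt q\bigr).$$

This lowers Tao's threshold from $q^{15/8}$ to $q^{3/2}$. It gives expansion for $q^{1/2+\varepsilon}\le|A|=|B|\le q^{1-\varepsilon}$, which is the largest range that subfields allow.

**Corollary 9.** *Let $P_1,P_2\in\mathbb Z[y]$ be linearly independent with $P_1(0)=P_2(0)=0$, and let the characteristic be large in terms of them. For $A_1,A_2,A_3\subset\mathbb F_q$, the number of $(x,y)$ with $(x,x+P_1(y),x+P_2(y))\in A_1\times A_2\times A_3$ is*
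$$\frac{|A_1||A_2||A_3|}q+O_{P_1,P_2}\Bigl(q^{1/4}\sqrt{|A_1||A_2||A_3|}\Bigr).$$
*Hence every set of size at least $C_{P_1,P_2}q^{5/6}$ contains such a progression with $y\ne0$.*

## 2. Proof of Theorem 1

Throughout, $Q=q^m$. Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

A *trace function* on $\mathbb A^N$ is a sequence $f=(f_m)$ such that each of $f$ and $\bar f$ is given by the Frobenius traces of an object of $D^b_c(\mathbb A^N_{\mathbb F_q},\overline{\mathbb Q}_\ell)$ that is mixed of integer weights. We let $\operatorname{cx}(f)$ be the least common bound for the complexities, in Sawin's sense [Sa], of two such objects. We use two facts, which follow from [Sa, Theorem 1.1], [De, Théorème 3.3.1] and the trace formula.

* **(T1)** Trace functions are closed under sums, differences, products, conjugation, polynomial substitution, and summation over some of the variables. We have $\operatorname{cx}(f\pm g)\le\operatorname{cx}(f)+\operatorname{cx}(g)$ and $\operatorname{cx}(fg)\le C\operatorname{cx}(f)\operatorname{cx}(g)$. Substitution and summation multiply complexity by at most $C$. Here $C$ depends only on the ambient dimensions and the degree of the substitution.
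* **(T2)** $\sum_xf_m(x)=\sum_i\pm\alpha_i^m$, with at most $\operatorname{cx}(f)$ terms. The signs and the $\alpha_i$ do not depend on $m$.

The indicator of $0\in\mathbb A^1$, additive and multiplicative characters, and the constants $Q^{\pm1/2}$ have absolutely bounded complexity [Sa, §7]. By (T1), indicators of constructible sets and point counts in constructible families therefore have bounded complexity.

**Lemma 2.1.** *For each nonzero trace function $f$ on $\mathbb A^N$ there is an integer $w(f)$ such that*
$$\|f_m\|_2^2\le C_N\operatorname{cx}(f)^2Q^{w(f)}\quad\text{for all }m,\qquad\limsup_m Q^{-w(f)}\|f_m\|_2^2\ge1 .$$

*Proof.* We first find an integer $w$ with
$$0<\limsup_mQ^{-w}\|f_m\|_2^2<\infty.\tag{1}$$
In this step the constants may depend on everything except $m$.

Partition $\mathbb A^N$ into finitely many smooth connected strata, on each of which $f$ is an integer combination of traces of pure lisse sheaves. The strata contribute nonnegatively to $\|f_m\|_2^2$. So it suffices to prove (1) on a stratum $U$ where $f\neq0$.

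If $U$ has field of constants $\mathbb F_{q^e}$, its contribution vanishes unless $e\mid m$. In that case it is $e$ times the contribution of $U$ viewed as a variety over $\mathbb F_{q^e}$. We may therefore assume that $U$ is geometrically connected, of dimension $d$.

On $U$ write $f=\sum n_it_{\mathcal L_i}$, where the $n_i$ are nonzero integers and the $\mathcal L_i$ are pairwise non-isomorphic, irreducible, pure lisse sheaves. Let $j$ be the largest weight that occurs, and let $g$ be the part of the sum of weight $j$. Then $\|f_m-g_m\|_2^2=O(Q^{j+d-1})$.

For $\mathcal L,\mathcal L'$ irreducible of weight $j$, the trace formula and Deligne's theorem give
$$Q^{-j-d}\sum_{x\in U(\mathbb F_Q)}t_{\mathcal L}(x)\overline{t_{\mathcal L'}(x)}=\operatorname{tr}\bigl(\mathrm{Fr}^m\mid(\mathcal L\otimes\mathcal L'^\vee)_{\pi_1^{\rm geom}}\bigr)+O(Q^{-1/2}).$$
The representation $\mathcal L\otimes\mathcal L'^\vee$ of $\pi_1(U)$ is pure of weight $0$, and it is semisimple by Chevalley's theorem. So the eigenvalues of $\mathrm{Fr}$ on the geometric coinvariants have modulus $1$, and the eigenvalue $1$ has multiplicity $\dim\operatorname{Hom}(\mathcal L',\mathcal L)$. It follows that $Q^{-j-d}\|g_m\|_2^2$ is bounded and has Cesàro mean $\sum n_i^2>0$, the sum being over the sheaves of weight $j$. This proves (1) on $U$ with $w=j+d$.

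Return to $\mathbb A^N$. By (T1) and (T2), $\|f_m\|_2^2=\sum c_i\alpha_i^m$, with distinct nonzero $\alpha_i$ and nonzero integers $c_i$ satisfying $\sum|c_i|\le C_N\operatorname{cx}(f)^2$. Put $R=\max|\alpha_i|$. The Cesàro mean of $|R^{-m}\sum c_i\alpha_i^m|^2$ is $\sum_{|\alpha_i|=R}c_i^2\ge1$. Comparison with (1) gives $R=q^w$, and both claims follow. ∎

*Proof of Theorem 1.* For a matrix $K$, write $K^{(j)}=KK^*KK^*\cdots$ with $j$ factors. If $\sigma_i$ are the singular values of $K_m$, then
$$\Sigma_j(m):=\|K_m^{(j)}\|_2^2=\sum_i\sigma_i^{2j}.$$
Passing from $K^{(j)}$ to $K^{(j+1)}$ uses two pullbacks by projections, one product and one summation. All take place in dimension at most $2(N+N')$, independently of $j$. So $K^{(j)}$ is a nonzero trace function of complexity at most $(C\operatorname{cx}(K))^j$.

Put $w_j=w(K^{(j)})\in\mathbb Z$. With $\Gamma=C_{N,N'}\operatorname{cx}(K)$, Lemma 2.1 gives
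$$\Sigma_j(m)\le\Gamma^{2j}Q^{w_j},\qquad\limsup_mQ^{-w_j}\Sigma_j(m)\ge1.\tag{2}$$
The inequalities $\Sigma_j^2\le\Sigma_{j-1}\Sigma_{j+1}$ and $\Sigma_{j+1}\le\Sigma_j\Sigma_1$, together with (2), give
$$w_j-w_{j-1}\le w_{j+1}-w_j\le w_1 .$$
A nondecreasing sequence of integers that is bounded above is eventually constant. Hence there are an integer $w$ and an index $j_0$ with $w_j=w_{j_0}+(j-j_0)w$ for $j\ge j_0$. For each fixed $m$,
$$\|K_m\|=\lim_{j\to\infty}\Sigma_j(m)^{1/2j}\le\Gamma Q^{w/2}.$$

Finally, $\Sigma_j(m)\le\|K_m\|^{2(j-j_0)}\Sigma_{j_0}(m)$. By (2),
$$1\le\Gamma^{2j_0}\Bigl(\limsup_mQ^{-w/2}\|K_m\|\Bigr)^{2(j-j_0)}$$
for all $j>j_0$. So the upper limit is at least $1$. ∎

Here are two immediate applications.

**Corollary 2.2.** *Let $p$ be the characteristic of $\mathbb F_q$.*

*(a) Let $F,G$ be nonconstant with $\deg F+\deg G<p$, let $J$ be any polynomial, and let $\lambda\ne0$. A set $A$ of points and a set $B$ of parameters $(a,b)$ of the curves $t=J(x)+aF(x)+bG(x)+\lambda ab$ have $|A||B|/q+O_{\deg F,\deg G}(\sqrt{q|A||B|})$ incidences.*

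*(b) Let $P\in\mathbb F_q[x,y]$ have degree $d<p$ and not be of the form $F(x)+G(y)$. Let $\psi$ be a nontrivial additive character. Then the matrix $\psi(P(x,y))$ has norm $O_d(\sqrt q)$.*

*Proof.* (a) Replacing $t$ by $t-J(x)$, assume $J=0$. The incidence matrix minus the constant $Q^{-1}$ is a trace function of bounded complexity. The proof of [Zh, Theorem 1.1] bounds its norm by $O(Q^{5/8})=o(Q)$. Apply Theorem 1.

(b) The moment $\Sigma_2$ is the character sum with phase $P(x,y)-P(x',y)-P(x,y')+P(x',y')$. This phase is nonconstant of degree less than $p$, so $\Sigma_2\ll Q^{7/2}$ by Weil's bound. The norm is therefore $O(Q^{7/8})=o(Q)$. Apply Theorem 1. ∎

## 3. Proof of Theorem 2

Theorem 2 and its consequences are trivial for bounded $q$, so we assume that $q$ is large. We use three standard facts.

* **(F1)** (Lang–Weil.) A constructible set of bounded complexity and dimension at most $d$ has $aq^d+O(q^{d-1/2})$ points over $\mathbb F_q$, where $a\ge0$ is a bounded integer.
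* **(F2)** [CDM] A nonempty definable set of bounded complexity has $aq^d+O(q^{d-1/2})$ elements, where $(d,a)$ lies in a fixed finite subset of $\mathbb Z_{\ge0}\times\mathbb Q_{>0}$. In a definable family, $(d,a)$ depends definably on the parameter. The set lies in a $d$-dimensional algebraic set of bounded complexity.
* **(F3)** [Ki] A definable set of bounded complexity is a Boolean combination of boundedly many sets $\{z:\exists t\in\mathbb F_q,\ g(z,t)=0\}$, with $g$ of bounded degree.

### 3.1. Counting paths

A *path of length $L$* is a sequence $v=(v_0,\dots,v_L)$ that starts in $X$, alternates between $X$ and $Y$, and has consecutive terms joined in $Z$. Repetitions are allowed. Let $B_{L,e}$ be the set of pairs $(v_0,v_L)$ for which the paths with these endpoints form a set of dimension $e$. It is constructible over $\mathbb F_q$, of complexity $O_{M,L}(1)$. Put $L_0=2\max(n,n')+1$.

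**Lemma 3.1.** *For $L\ge L_0$ we have $2e+\dim B_{L,e}\le Lw$. If $L$ is odd, equality forces $\dim B_{L,e}=n+n'$.*

*Proof.* Work in a large algebraically closed extension of $\overline{\mathbb F}_q$. Strict balance persists there, because the existence of a violating pair of given complexity is a first-order statement. Write $\delta(a/b)$ for the transcendence degree of a tuple $a$ over $\overline{\mathbb F}_q(b)$. Call a vertex *generic over $b$* if this degree equals the dimension of its side, $X$ or $Y$.

For an edge $(x,y)\in Z$, strict balance applied to the loci of $x$ and $y$ gives
$$\omega(x,y/b):=2\delta(x,y/b)-\delta(x/b)-\delta(y/b)\le w,$$
with equality only if $x$ and $y$ are both generic over $b$. For a path of any length $L$, the inequality $\delta(v/b)\le\delta(v_0/b)+\sum_i\delta(v_i/v_{i-1},b)$ rearranges to
$$2\delta(v/b)\le\delta(v_0/b)+\delta(v_L/b)+\sum_{i=1}^L\omega(v_{i-1},v_i/b).\tag{3}$$

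Choose a path $v$ with endpoints $b=(v_0,v_L)$ such that $\delta(b)=\dim B_{L,e}$ and $\delta(v/b)=e$.

If no vertex is generic over $b$, then (3) gives $2e\le L(w-1)$. Since $\delta(b)<L$, we get $2e+\delta(b)<Lw$.

Otherwise some $v_j$ is generic over $b$, and so is independent of $b$. Put $d_i=\delta(v_i)$, $v'=(v_0,\dots,v_j)$ and $v''=(v_j,\dots,v_L)$. Then
$$e\le d_j+\delta(v'/v_0,v_j)+\delta(v''/v_j,v_L)=\delta(v')+\delta(v'')-d_0-d_j-d_L .$$
Applying (3) to $v'$ and $v''$ over the empty tuple gives
$$2e+\delta(b)\le\sum_{i=1}^L\omega(v_{i-1},v_i)+\bigl(\delta(b)-d_0-d_L\bigr)\le Lw .$$
Equality forces $v_0$ and $v_L$ to be generic and independent. For odd $L$ this means $\delta(b)=n+n'$. ∎

### 3.2. The spectral gap

We first extend $K$ to a trace function. Let $g$ be as in (F3), of degree at most $d$ in $t$. Let $\nu(z)$ count the roots of $g(z,\cdot)$ in $\mathbb F_q$, with $\nu(z)=0$ if $g(z,\cdot)\equiv0$. The indicator of $\{z:\exists t,\ g(z,t)=0\}$ is
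$$1_{g(z,\cdot)\equiv0}+1-\prod_{i=1}^d\bigl(1-\nu(z)/i\bigr).$$
Products of counting functions count points on fibre products. So, for some bounded integer $h\geq1$, the function $hK$ is a bounded integer combination of functions counting rational points in the fibres of maps $W\to Z$. These maps are constructible of bounded complexity and have finite geometric fibres.

The same formula over $\mathbb F_Q$ defines a trace function $\tilde K$ of bounded complexity with $\tilde K_1=hK$. If $K=1_Z$, we take $h=1$ and $\tilde K=1_Z$. Put $T_m=Q^{-w/2}\tilde K_m$.

Let $\lambda_1(m)\ge\lambda_2(m)\ge\cdots$ be the squared singular values of $T_m$, padded with zeros. The number $\|\tilde K^{(L)}_m\|_2^2$ is an integer combination of point counts of constructible sets. Each of these maps with finite fibres to the set of pairs of paths of length $L$ with common endpoints. By Lemma 3.1, that set has dimension at most $Lw$ when $L\ge L_0$. Thus (F1) gives
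$$\sum_i\lambda_i(m)^{L_0}\le C_0,\qquad\sum_i\lambda_i(m)^L\in\mathbb Z+O_{M,L}(Q^{-1/2})\quad(L\ge L_0),\tag{4}$$
where $C_0\geq1$ is bounded.

**Proposition 3.2.** *There is $\Phi\in\mathbb Z[t]$, depending only on $M$, such that $\Phi(0)\ne0$ and*
$$\|\Phi(T_1T_1^*)T_1\|\ll q^{-1/2}.$$
*If $\|T_m\|\le1$ for all $m$, one may take $\Phi(t)=t-1$.*

*Proof.* By (4), $\lambda_i(m)\le(C_0/i)^{1/L_0}$. Take any sequence $m\to\infty$ along which every $\lambda_i(m)$ has a limit $\lambda_i$. By (4) and dominated convergence, $\sum_i\lambda_i^L\in\mathbb Z$ for all $L>L_0$. So
$$\sum_{L>L_0}\Bigl(\sum_i\lambda_i^L\Bigr)z^L=\sum_i\frac{(\lambda_iz)^{L_0+1}}{1-\lambda_iz}$$
has integer coefficients and is meromorphic on $\mathbb C$. Its poles are simple, and they are exactly the numbers $1/\lambda_i$ with $\lambda_i\neq0$.

By Borel's theorem [Bo], an integer power series that is meromorphic in a disc of radius greater than $1$ is rational. By Fatou's lemma [Fa], its reduced denominator can be taken in $1+z\mathbb Z[z]$. So the distinct nonzero $\lambda_i$ are exactly the roots of a monic squarefree integer polynomial, say of degree $r$.

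Their product is at least $1$. The arithmetic–geometric mean inequality therefore gives $r\le\sum\lambda_i^{L_0}\le C_0$. The roots lie in $(0,C_0]$. Only finitely many monic integer polynomials have degree at most $C_0$ and all roots in $(0,C_0]$; let $\Phi$ be their product. If all $\|T_m\|\le1$, then the roots are at most $1$ and have product at least $1$, so we may take $\Phi=t-1$ instead.

We claim that
$$\|\Phi(T_mT_m^*)T_m\|=\max_i\lambda_i(m)^{1/2}|\Phi(\lambda_i(m))|\longrightarrow0 .$$
If not, the uniform decay of $\lambda_i(m)$ in $i$ gives a fixed $i$ and a subsequence on which the $i$-th term stays away from zero. Passing to a further subsequence on which all eigenvalues converge contradicts the choice of $\Phi$.

The matrices $\Phi(T_mT_m^*)T_m$ form a trace function of bounded complexity. Theorem 1 with $a=-1$ finishes the proof. ∎

Write $T=T_1$. Since $\Phi(0)\ne0$, each singular value of $T$ is either $O(q^{-1/2})$ or $\gg1$. By (4), there are boundedly many of the second kind.

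### 3.3. The partition

This step adapts the idea of Tao's spectral proof [T2]. Put
$$R(t)=\bigl(1-\Phi(t)/\Phi(0)\bigr)^{L_0},\qquad U=R(TT^*)T.$$
Since $\Phi$ divides $1-R$ and $\|T\|\ll1$, we have
$$\|T-U\|\ll q^{-1/2}.\tag{5}$$
Since $t^{L_0}$ divides $R$, the $O(q^n)$ small singular values of $T$ contribute $O(q^{n-2L_0-1})$ to $\|U\|_2^2$. So $U$ is within $O(q^{-1/2})$, in Hilbert–Schmidt norm, of a matrix of bounded rank.

The matrix $U$ is a fixed rational combination of the $T^{(L)}$ with $L>L_0$ odd. Fix such an $L$ and put $e_0=(Lw-n-n')/2$. For $e\ne e_0$, Lemma 3.1 shows that the entries on $B_{L,e}$ contribute
$$O\bigl(q^{\dim B_{L,e}+2e-Lw}\bigr)=O(q^{-1})$$
to $\|T^{(L)}\|_2^2$. On $B_{L,e_0}$, by (F1) and (F2), the entries are $q^{-(n+n')/2}(s_L+O(q^{-1/2}))$, where $s_L$ is a definable weight of bounded complexity. Hence
$$\|U-q^{-(n+n')/2}s\|_2\ll q^{-1/2},\tag{6}$$
where $s$ takes values in a fixed finite set of rationals and has definable level sets of bounded complexity.

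By (F2), the set $\{y:s(x,y)\ne s(x',y)\}$ has either $O(q^{n'-1})$ or $\gg q^{n'}$ elements. Write $x\sim x'$ in the first case. For large $q$ this is a definable equivalence relation. The vectors $r_x=q^{-n'/2}s(x,\cdot)$ have bounded norm, and $\|r_x-r_{x'}\|_2\ge3\eta$ for $x\not\sim x'$, with $\eta\gg1$.

By (6) and the low-rank approximation of $U$, there is a subspace $H$ of bounded dimension with
$$\sum_x\operatorname{dist}(r_x,H)^2\ll q^{n-1}.$$
So all but $O(q^{n-1})$ of the $r_x$ lie within $\eta$ of $H$. Inequivalent vectors among these project to $\eta$-separated points of a bounded ball in $H$. Thus boundedly many classes cover all but $O(q^{n-1})$ points. Take as cells those of these classes that have $\gg q^n$ elements. Put the remaining $O(q^{n-1})$ points in one further cell. Partition $Y(\mathbb F_q)$ in the same way.

Let $X_i,Y_j$ be large cells. Choose $x,x'\in X_i$ and $y,y'\in Y_j$ independently and uniformly. With probability $1-O(1/q)$,
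$$s(x,y)=s(x',y)=s(x',y').$$
Fixing a suitable $(x',y')$ shows that $s$ equals a constant $s_{ij}$ on all but $O(q^{n+n'-1})$ elements of $X_i\times Y_j$. Let $D=s_{ij}/h$ on these products, and $D=0$ elsewhere. Then $q^{-(n+n')/2}\|s-hD\|_2\ll q^{-1/2}$.

Combine this with (5) and (6), and multiply by $q^{w/2}/h$. Since $(w-n-n')/2=-c$, this proves Theorem 2. ∎

**Remark 3.3.** The partitions may be refined by boundedly many definable sets of bounded complexity. Also, changing $D$ by bounded amounts in $O(q^{n+n'-1})$ entries changes $q^{-c}D$ by $O(q^{(w-1)/2})$ in norm. So cells of $X(\mathbb F_q)$ of size $O(q^{n-1})$ may be merged into a large cell, and likewise for $Y$.

## 4. Regularity, incidences and eigenvalues

*Proof of Corollary 3.* By (F2), choose algebraic sets $X\supset V$ and $Y\supset W$ of bounded complexity with $|V|\asymp q^{\dim X}$ and $|W|\asymp q^{\dim Y}$. The set $Z=X\times Y$ is strictly balanced, with $c=0$ and $w=n+n'$.

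Apply Theorem 2 to $1_E$, restrict to $V\times W$, and merge the small cells by Remark 3.3. This gives the estimate with the value $D_{ij}$ of $D$ in place of $d_{ij}$. Taking $A=V_i$ and $B=W_j$ shows that $d_{ij}=D_{ij}+O(q^{-1/2})$, and the corollary follows. ∎

*Proof of Corollary 4.* For $Z=\{f=0\}$ we have $c=1$ and $w=2$. Let $X',Y'$ be irreducible with $s=\dim X'+\dim Y'\le3$. If $s\le1$, then $2\dim(Z\cap(X'\times Y'))-s\le s\le1$. If $s\in\{2,3\}$, then $f$ does not vanish on $X'\times Y'$, so this quantity is at most $s-2\le1$. Hence Theorem 2 applies.

For the last assertion, make all cells large by Remark 3.3, and apply the assumed estimate to pairs of cells. This gives $D=1+O(\varepsilon_M+q^{-1/2})$. The values of $D$ lie in a fixed finite set, so $D=1$. ∎

*Proof of Theorem 5.* Take $X=Y=G$ and $Z=\{(g,gv):g\in G,\ v\in V\}$, so that $w=2d$. To check strict balance we may take $X',Y'$ closed. We have
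$$\dim\bigl(Z\cap(X'\times Y')\bigr)\le\min(\dim X',\dim Y')+d .$$
So a violating pair has $\dim X'=\dim Y'$, and the closed subset $\{(g,v):gv\in Y'\}$ of the irreducible variety $X'\times V$ has full dimension. Hence $X'v=Y'$ for every $v\in V$. Thus $V$ lies in a coset of the closed subgroup $\{g:X'g=X'\}$. This subgroup must be $G$, so $X'=Y'=G$, a contradiction.

By Theorem 2, only boundedly many singular values of $1_Z$ exceed $Cq^{d-1/2}$. But $1_Z$ is the matrix of $\sum_{v\in V(\mathbb F_q)} v$ in the regular representation, where $\rho$ occurs $\dim\rho$ times. This proves the first claim.

If $G$ is semisimple and simply connected, the least dimension of a nontrivial irreducible representation of $G(\mathbb F_q)$ tends to infinity with $q$ [LS]. This proves the second. ∎

*Proof of Theorem 6.* We use only the following properties from [LU]. The graph $D(k,q)$ is bipartite on two copies of $\mathbb F_q^k$. Each vertex has exactly one neighbour with a prescribed first coordinate. That neighbour is given by integer polynomials, independent of $q$, in the vertex and this coordinate. The automorphism group is transitive on each side and on the edges. Constants now depend on $k$.

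For a vertex $x$ on the first side over $\overline{\mathbb F}_q$, consider the Zariski closure of the set of endpoints of walks of length $2j$ from $x$. These walks are parametrized by $\mathbb A^{2j}$, so the closures are irreducible. They increase with $j$, and they are constant once two consecutive ones agree. So they stabilize by $j=k$ at a variety $X(x)$ of bounded complexity. Over a large field $\mathbb F_Q$ containing the coordinates of $x$, the walks of length $2k$ have $\asymp Q^{\dim X(x)}$ distinct endpoints. By transitivity, $\dim X(x)$ does not depend on $x$.

Let $X=X(0)$, let $Y$ be the closure of its set of neighbours, and let $Z$ be the set of edges between them. The set $X\sqcup Y$ is closed under taking neighbours. Hence $Z\cong X\times\mathbb A^1\cong Y\times\mathbb A^1$ and $w=2$. As in the previous proof, a closed violating pair $X',Y'$ would be closed under taking neighbours. Then $X'\supset X(x)$ for $x\in X'$, which forces $X'=X$ and $Y'=Y$. So $Z$ is strictly balanced.

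Over $\mathbb F_Q$ this graph is $Q$-regular, so $\|T_m\|=1$. Proposition 3.2 with $\Phi=t-1$ shows that each of its eigenvalues over $\mathbb F_q$ satisfies
$$|\lambda|\ll\sqrt q\qquad\text{or}\qquad q-|\lambda|\ll\sqrt q.$$
The graph is a union of components of $D(k,q)$, and all components of $D(k,q)$ are isomorphic. Every ball of radius $2k$ centred in $X(\mathbb F_q)$ contains a positive proportion of $X(\mathbb F_q)$. So the components have bounded diameter $\Delta$.

A connected $q$-regular edge-transitive graph of diameter $\Delta$ has $q-\lambda_2\ge q/\Delta^2$ [Ch, Chapter 7]. For large $q$, the second alternative therefore forces $\lambda=\pm q$. ∎

## 5. The Elekes–Szabó theorem

As in [ES, RSZ], we use Cauchy–Schwarz to pass to an incidence problem. For an admissible surface $S$, put
$$Z_0=\{((x,x'),(y,y')):\ (x,y,z),(x',y',z)\in S\text{ for some }z\}\subset\mathbb A^2\times\mathbb A^2 .$$
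This set is constructible of dimension $3$. By admissibility, any three of $x,x',y,y'$ determine the fourth up to boundedly many choices. In particular, both projections to $\mathbb A^2$ have fibres of dimension at most $1$.

Call an irreducible closed curve $X'\subset\mathbb A^2$ *bad* if $Z_0$ contains a dense subset of $X'\times Y'$ for some irreducible closed curve $Y'$. Neither curve can be a horizontal or vertical line. Both have bounded degree, since they are components of closures of fibres of $Z_0$. So the pairs of normalized equations of such curves form a constructible set of bounded complexity. In particular, if the number of bad curves is finite, then it is bounded.

**Lemma 5.1.** *Over any algebraically closed field $k_0$, an admissible surface with infinitely many bad curves is group-like.*

*Proof.* Let $\delta$ denote transcendence degree over $k_0$. There is a pair $X'_t,Y'_t$ as above whose tuple of coefficients $t$ has $\delta(t)=1$, and for which $X'_t$ is not defined over $k_0$. Take $((x,x'),(y,y'))$ generic in $X'_t\times Y'_t$ over $t$, and take $z$ as in the definition of $Z_0$. The six objects $x,x',y,y',z,t$ have total transcendence degree $3$.

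We have $\delta(x,x')=2$, since otherwise $X'_t$ would be defined over $k_0$. So $t$ is algebraic over $(x,x')$, and $\delta(x,x',y,y')=3$. Since $x'$ is algebraic over $(x,y,y')$, we get $\delta(y,y')=2$. So $t$ is also algebraic over $(y,y')$.

It follows that in each of the four triples
$$\{x,y,z\},\qquad\{x',y',z\},\qquad\{x,x',t\},\qquad\{y,y',t\},$$
any two members are independent and the third is algebraic over them. Any other triple contains two members of one of these four and one object outside it. All six objects are then algebraic over that triple, so it is independent.

These are the hypotheses of Hrushovski's group configuration theorem [EH, §2]. It gives, after an independent extension of the base field, a connected one-dimensional algebraic group with independent generic points $a,b,c$ such that the six objects are interalgebraic with $a,b,c,a+b,b+c,a+b+c$, in some order. Every dependent triple among the latter sums to zero after a choice of signs. Applying this to the generic point $(x,y,z)$ of $S$ proves the lemma. ∎

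*Proof of Theorem 7.* We use only that there are finitely many bad curves for each ordering of the coordinates, which holds by Lemma 5.1. For real functions on $\mathbb F_q$, put
$$\Lambda(f,g,h)=\sum_{x,y,z}\mu(x,y,z)f(x)g(y)h(z).$$
By Cauchy–Schwarz,
$$|\Lambda(f,g,h)|^2\le\|h\|_2^2\sum_{x,x',y,y'}K\bigl((x,x'),(y,y')\bigr)f(x)f(x')g(y)g(y'),\tag{7}$$
where $K=\sum_z\mu(x,y,z)\mu(x',y',z)$. This is a definable weight of bounded complexity, supported on $Z_0$.

Let $X_0$ be the union of the bad curves. It is defined over $\mathbb F_q$, and it meets each horizontal or vertical line in $O(1)$ points. For fixed $(x,x')$, the weight $K$ is a matrix in $(y,y')$ with bounded absolute row and column sums. By Schur's test, applied twice, the terms with $(x,x')\in X_0$ contribute $O(\|f\|_2^2\|g\|_2^2)$ to the sum in (7).

Put $X=\mathbb A^2\setminus X_0$, $Y=\mathbb A^2$ and $Z=Z_0\cap(X\times Y)$. Then $\dim Z=3$ and $w=2$. We have
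$$\dim\bigl(Z\cap(X'\times Y')\bigr)\le\min(\dim X',\dim Y')+1.$$
So a violation of strict balance would require two curves whose product meets $Z$ in dimension $2$. This is excluded by the removal of $X_0$. By Theorem 2, the rest of the sum in (7) equals
$$\frac1q\sum_{i,j}D_{ij}\Bigl(\sum_{(x,x')\in X_i}f(x)f(x')\Bigr)\Bigl(\sum_{(y,y')\in Y_j}g(y)g(y')\Bigr)+O\bigl(q^{1/2}\|f\|_2^2\|g\|_2^2\bigr).$$

Now apply Theorem 2 again, in the dense case, to each cell $X_i\subset\mathbb F_q\times\mathbb F_q$. By Remark 3.3, there is a single partition $\mathcal P$ of $\mathbb F_q$ into cells of size $\gg q$ such that each matrix $1_{X_i}$ is within $O(q^{1/2})$ in norm of a matrix constant on products of cells. We choose $\mathcal P$ to work for all orderings of the coordinates.

If $f$ has mean zero on each cell of $\mathcal P$, the first bracket is $O(q^{1/2}\|f\|_2^2)$. The second is always at most $q\|g\|_2^2$ in absolute value. Hence
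$$|\Lambda(f,g,h)|\ll q^{1/4}\|f\|_2\|g\|_2\|h\|_2 .$$
By symmetry, the same holds if $g$ or $h$ has mean zero on each cell. Let $\mathsf E$ denote averaging over the cells. Telescoping gives, for all $f,g,h$,
$$\Lambda(f,g,h)=\Lambda(\mathsf Ef,\mathsf Eg,\mathsf Eh)+O\bigl(q^{1/4}\|f\|_2\|g\|_2\|h\|_2\bigr).$$

For the indicators of $A_i\subset V_i$, the main term is $\theta'|A_1||A_2||A_3|/q$, where
$$\theta'=\frac{q\,\Lambda(1_{V_1},1_{V_2},1_{V_3})}{|V_1||V_2||V_3|}.$$
By (F2), $\theta'=\theta+O(q^{-1/2})$ with $\theta$ in a fixed finite set. Replacing $\theta'$ by $\theta$ costs $O(\sqrt{|A_1||A_2||A_3|})$. ∎

Both corollaries use the following observation. Suppose that a complex surface is group-like. Taking a local logarithm on the group gives a local equation $\alpha(x)+\beta(y)+\gamma(z)=0$, with nonconstant analytic $\alpha,\beta,\gamma$. Writing the surface locally as $z=\phi(x,y)$, we obtain
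$$\phi_x/\phi_y=a(x)/b(y)\tag{8}$$
for some nonzero analytic $a,b$.

Also, in a family of bounded complexity, finiteness of the set of bad curves is a first-order property over algebraically closed fields. It therefore transfers from $\mathbb C$ to all large characteristics.

*Proof of Corollary 8.* The polynomial $P$ depends on both variables. Delete the at most $d$ values of $x$ for which $P(x,\cdot)$ is constant, and likewise for $y$. The graph $S$ of $P$ over the remaining values is admissible.

We show that, over $\mathbb C$, equation (8) for $\phi=P$ forces one of the excluded forms. Specializing one variable at a time, we may take $a$ and $b$ rational. By the Gordan–Noether form of Lüroth's theorem, $P=H(R)$ with $H,R$ polynomials and $\mathbb C(R)$ algebraically closed in $\mathbb C(x,y)$. Then
$$a(x)\,dx+b(y)\,dy=u\,dR$$
for a rational function $u$. The left side is closed, so $du\wedge dR=0$. Hence $u=u_0(R)$ for some rational function $u_0$.

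If $u_0$ has a pole at $r\in\mathbb C$, then the form has a pole along every component of the curve $R=r$. These components are therefore horizontal or vertical lines, so $R-r=F(x)G(y)$. Otherwise $u_0$ is a polynomial. Then $u_0(R)$ divides both of the polynomials $a(x)$ and $b(y)$, so it is constant, and $R=F(x)+G(y)$.

The excluded forms involve polynomials of degree at most $d$, so they too are described by a first-order condition. By Lemma 5.1 and transfer, the proof of Theorem 7 applies to $S$ in large characteristic. Summing over the cells gives
$$\tfrac14|A||B|\le\bigl|S\cap(A\times B\times P(A,B))\bigr|\ll\frac{|A||B||P(A,B)|}q+q^{1/4}\sqrt{|A||B||P(A,B)|}.$$
This rearranges to the claim. ∎

*Proof of Corollary 9.* Let $S$ be the image of the map $(x,y)\mapsto(x,u,v)=(x,x+P_1(y),x+P_2(y))$, and let $\mu$ count rational preimages. The surface is admissible because $P_1$, $P_2$ and $P_1-P_2$ are nonconstant.

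Over $\mathbb C$, write locally $x=\phi(u,v)$. Then
$$\phi_u/\phi_v=-P_2'(y)/P_1'(y)=R(u-v)$$
for an algebraic function $R$, since $u-v=(P_1-P_2)(y)$. Equation (8) would give $(\log R)''=0$. An algebraic function with this property is constant, which contradicts the linear independence of $P_1$ and $P_2$. So the proof of Theorem 7 applies in large characteristic.

Peluse [Pe, Theorem 1.2] proved the asserted formula with $q^{7/16}$ in place of $q^{1/4}$. Applied to triples of cells, it gives $\theta=1+O(q^{-1/16})$. Hence $\theta=1$ for large $q$. Summing over the cells proves the formula. The last assertion follows because $y=0$ accounts for only $|A|$ progressions in a set $A$. ∎
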